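\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{repeatmain}{Theorem \ref{thm:main} (restated)}
\newtheorem*{repeateuler}{Lemma \ref{lem:euler} (restated)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\size}{\mathsf{size}}
\newcommand{\frust}{\mathsf{frust}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tY}{\widetilde{Y}}

\title{Deterministic counting from spectral independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

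\begin{abstract}
Spectral independence underlies many of the best randomized algorithms for partition functions. The known deterministic algorithms need stronger properties, such as correlation decay, zero-freeness or coupling independence. It is therefore natural to ask whether a bound on the covariance matrix can replace randomness.

In this note we show that it can, in quasi-polynomial time, for pairwise interactions. Consider a spin system on $n$ sites whose interaction matrix has bounded norm, and whose covariance matrix has bounded norm under all external fields and at all higher temperatures. We approximate its partition function within a factor $e^{\pm\eps}$, deterministically, in time $\exp(O(\log^5(n/\eps)))$. There is no assumption on degrees. The result covers every Ising model that satisfies the spectral condition of Eldan, Koehler and Zeitouni, and also a class of log-concave integrals.

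The proof resembles an argument of Aharonov and Grilo (ITCS 2021), who verify a randomized computation by testing local constraints on its snapshots for all random strings together. We replace each snapshot of a random walk by a low-degree polynomial in the random string. These polynomials nearly satisfy the propagation constraints, and they still do so when the string is pseudorandom. This forces the pseudorandom walk to give the right answer.
\end{abstract}

\section{Introduction}

Random walks are our most general tool for approximate counting, and we do not know how much of their randomness is needed. Aharonov and Grilo~\cite{AG21} showed that deciding whether a walk with local moves stays clear of marked strings is MA-complete. Hence, short of proving MA${}={}$NP, a derandomization has to exploit some property of the walk. In~\cite{AG19,CRS26} this property is a large promise gap.

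For spin systems the natural candidate is \emph{spectral independence}~\cite{ALO20}, which bounds the largest eigenvalue of the matrix of correlations. It implies rapid mixing in great generality~\cite{ALO20,CE22}. Deterministic algorithms have so far asked for more: decay of correlations~\cite{Wei06}, a zero-free region~\cite{Bar16,PR17}, or coupling independence~\cite{CFGZZ25}.

The Ising model displays the difference. Glauber dynamics mixes rapidly whenever the eigenvalues of the interaction matrix $J$ lie in an interval of length less than $1$~\cite{EKZ22,AJKPV22}. The corresponding deterministic result bounds the row sums $\sum_j|J_{ij}|$ instead~\cite{BB21}. If $J$ is a symmetric Hadamard matrix divided by $3\sqrt n$, then the interval has length $2/3$ while the row sums are $\sqrt n/3$. There are deterministic quasi-polynomial algorithms for \emph{random} dense matrices~\cite{BHLLR25}, but we know of none that works for every matrix satisfying the spectral condition.

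The goal of this work is to give such an algorithm, and to derive it from a covariance bound alone. We write a configuration of $n$ spins with $q$ states as a vector $x\in\{e_1,\dots,e_q\}^n\subset\R^{qn}$. A symmetric matrix $J$ and a field $y\in\R^{qn}$ define
\[
Z(J,y)=\sum_x \exp\Big(\tfrac12\langle x,Jx\rangle+\langle y,x\rangle\Big),
\]
and a distribution $\mu_{J,y}$ that is proportional to the summands. We call $J$ \emph{$C$-spectrally independent} if
$\|\Cov(\mu_{tJ,y})\|\le C$ for all $t\in[0,1]$ and all $y$.\footnote{The definition in~\cite{ALO20} quantifies over pinnings, at a single temperature. The version with arbitrary fields is the one that arises from stochastic localization~\cite{CE22}.}

\begin{theorem}\label{thm:main}
Fix $q$ and $C$. There is a deterministic algorithm that, given a $C$-spectrally independent $J$ with $\|J\|\le C$, a field $y$ and $\eps\in(0,\frac12)$, computes $\log Z(J,y)$ up to additive error $\eps$ in time $\exp(O(\log^5(n/\eps)))$.
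\end{theorem}

Throughout, inputs are rational, and we omit from running times a factor polynomial in the input length. The same algorithm gives the next two results.

\begin{corollary}[Ising models under the spectral condition]\label{cor:ising}
Fix $\gamma>0$. If $J$ is symmetric and $\lambda_{\max}(J)-\lambda_{\min}(J)\le1-\gamma$, then for every field $y$ the sum
$\sum_{x\in\{\pm1\}^n}e^{\langle x,Jx\rangle/2+\langle y,x\rangle}$
can be approximated within a factor $e^{\pm\eps}$ in deterministic time $\exp(O(\log^5(n/\eps)))$.
\end{corollary}

\begin{corollary}[Log-concave integrals]\label{cor:concave}
Fix $C$. If $A$ is a matrix with rows $a_1,\dots,a_n$ and $\|A\|\le C$, and $G$ is a standard Gaussian vector, then
$\E\prod_j\big(1+e^{-y_j-\langle a_j,G\rangle}\big)^{-1}$
can be approximated within a factor $e^{\pm\eps}$ in deterministic time $\exp(O(\log^5(n/\eps)))$.
\end{corollary}

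The last quantity is the marginal likelihood of Bayesian logistic regression. Its proof applies to any concave functions that satisfy the derivative bounds of Definition~\ref{def:instance}. For other recent deterministic algorithms for Gaussian integrals, see~\cite{Bar26}.

We now describe the idea, by comparison with~\cite{AG21}. A single run of a randomized computation says little about its typical output. For this reason Aharonov and Grilo, following Kitaev and Bravyi and Terhal~\cite{BT09}, work with the snapshots of the computation for \emph{all} random strings. They show that if this collection nearly satisfies the constraints between consecutive snapshots, then it reveals the true behavior of the computation. Their collection has exponential size. We show that for the walks we need, and for one small layer of the randomness at a time, it can be replaced by polynomials of logarithmic degree. The extent to which these polynomials violate the constraints is bounded by finitely many moments of the random string. The test of the history therefore survives when the string has only limited independence.

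Several ingredients come from earlier work. The interpolation between temperatures is the Polchinski flow, as used by Bauerschmidt, Bodineau and Dagallier~\cite{BB19,BBD24}. Computing its gradient by nested Langevin walks follows the randomized algorithm of Huang et al.~\cite{HZDMZ24}. The generator, a sum of Gaussian vectors with limited independence, and its analysis one summand at a time, are due to Kane~\cite{Kan11}; see also~\cite{KM22}. Certifying a polynomial approximation under a pseudorandom distribution by checking the gates is reminiscent of Braverman's proof for $\mathrm{AC}^0$~\cite{Bra10}. Our contribution is the notion of a \emph{tame} map (Definition~\ref{def:tame}), and the proof that spectral independence preserves tameness along the flow.

\subsection{Conclusions, future work and open questions}

Our running time is quasi-polynomial, and we do not obtain a polynomial-time scheme. The constant in the exponent also grows very quickly with $C$.

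We use the covariance bound for all fields. We do not know whether a bound for all pinnings is enough, or whether interactions among more than two spins can be handled under the same hypothesis.

Finally, our gates must be analytic at a fixed scale. This excludes hard walls, so the method does not approximate the volume of a polytope given by its facets, a problem discussed in~\cite{GN24}.

\medskip
\noindent\textbf{Organization.}
Section~\ref{sec:prelim} fixes notation and states a general theorem on Gaussian integrals. Section~\ref{sec:histories} develops low-degree histories. Section~\ref{sec:algorithm} gives the algorithm, and Section~\ref{sec:applications} derives the three results above. Two standard discretization estimates are proved in Appendices~\ref{ap:euler} and~\ref{ap:seeds}.

\section{Preliminaries}\label{sec:prelim}

We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm. For a random vector $X$ we write $\|X\|_p=(\E|X|^p)^{1/p}$.

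\subsection{Derivatives and majorants}

Let $f:\R^a\to\R^b$ be smooth. We regard $D^jf(x)$ as a linear map from the Euclidean space $(\R^a)^{\otimes j}$ to $\R^b$. When $b=1$, its operator norm is thus the Frobenius norm of the tensor of partial derivatives. The \emph{majorant} of $f$ is
\[
M_f(z)=\sum_{j\ge1}\frac{z^j}{j!}\,\sup_x\|D^jf(x)\|\ \in[0,\infty],\qquad z\ge 0 .
\]
For a matrix $A$ and a constant vector $c$ we have
\begin{equation}\label{eq:majorant}
M_{f+g}\le M_f+M_g,\qquad M_{Af+c}\le\|A\|M_f,\qquad M_{g\circ f}(z)\le M_g(M_f(z)).
\end{equation}
To see the last inequality, recall Fa\`a di Bruno's formula. It writes $D^j(g\circ f)$ as a sum, over partitions $\pi$ of $\{1,\dots,j\}$, of the maps $D^{|\pi|}g\circ\bigotimes_{B\in\pi}D^{|B|}f$, each preceded by a permutation of the tensor factors. Operator norms are multiplicative under tensor products. Hence the norms are bounded by the scalar version of the same formula.

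\subsection{Gaussian space}

Let $Y$ be a standard Gaussian vector in $\R^N$, and let $w=\sum_{j\ge0}w_j$ be the Hermite decomposition of a smooth function $w(Y)$ whose derivatives are bounded. We use two standard facts (see~\cite[Chapter 11]{OD14}):
\begin{equation}\label{eq:hermite}
\sum_{i\ge j}\|w_i\|_2^2\le\frac{\E\|D^jw\|^2}{j!},
\qquad\qquad
\|w_j\|_p\le(p-1)^{j/2}\|w_j\|_2\quad(p\ge2).
\end{equation}
The first follows from $\E\|D^jw\|^2=\sum_i i(i-1)\cdots(i-j+1)\|w_i\|_2^2$. The second is hypercontractivity.

Given an integer $k\ge1$, we let $\Pi w=w_0+\dots+w_k$, and we apply $\Pi$ to vector-valued functions coordinate by coordinate. We set $K=2k(k+1)$. The symbol $\tY$ denotes any random vector in $\R^N$ whose coordinates are $K$-wise independent standard Gaussians. Every polynomial of degree at most $K$ has the same expectation at $\tY$ as at $Y$.

\subsection{Gaussian integrals}

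We will prove one statement that contains all the results of the introduction.

\begin{definition}[Admissible instance]\label{def:instance}
Fix integers $q,R,C\ge1$, and let $d=qn$. An instance consists of a positive semidefinite $d\times d$ matrix $J$ and smooth functions $\varphi_1,\dots,\varphi_n:\R^q\to\R$, whose values and gradients can be computed to any precision in polynomial time. For $y=(y_1,\dots,y_n)\in\R^d$ and a standard Gaussian vector $G\in\R^d$, put
\[
\Phi(y)=\sum_j\varphi_j(y_j),\qquad
F_t(y)=\log\E\exp\Phi\big(y+\sqrt{tJ}\,G\big),\qquad m_t=\nabla F_t .
\]
The instance is \emph{admissible} if
\begin{enumerate}
\item $\|D^i\nabla\varphi_j(x)\|\le i!\,R^i$ for all $i\ge0$, all $j$ and all $x$;
\item $\|J\|\le C$, and $\|\nabla^2F_t(y)\|\le C$ for all $t\in[0,1]$ and all $y$.
\end{enumerate}
\end{definition}

In an admissible instance $m_t$ is $C$-Lipschitz. Also $|m_t|\le\sqrt d$, because $m_t(y)$ is an average of values of $\nabla\Phi$.

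\begin{theorem}\label{thm:general}
For an admissible instance, $F_1(y)$ can be computed up to additive error $\eps$ in deterministic time $\exp(O(\log^5(n/\eps)))$.
\end{theorem}

All constants hidden by $O(\cdot)$ and $\poly(\cdot)$ below depend only on $q,R,C$.

\section{Low-degree histories}\label{sec:histories}

\subsection{Intuition}

Suppose that the output $w(Y)$ of a computation is close to the polynomial $\Pi w(Y)$ for Gaussian $Y$. This does not yet tell us anything about $w(\tY)$, since $\tY$ may be concentrated exactly where the approximation fails.

So we approximate the whole history of the computation, and not only its output. Each snapshot $u(Y)$ is replaced by $\Pi u$. Linear steps commute with $\Pi$, so their constraints still hold exactly. At a nonlinear step $u\mapsto g(u)$, we have to compare $g(\Pi u)$ with $\Pi(g\circ u)$. If $g$ acts on constant-size blocks and $u$ fluctuates very little, then $g$ may be replaced by its Taylor polynomial. The comparison then involves only moments, which are the same for $Y$ and $\tY$.

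It follows that the polynomials, evaluated at $\tY$, form a nearly valid history. For a contracting walk, a nearly valid history ends close to the true output. Hence $w(\tY)$ is close to $\Pi w(\tY)$ after all.

\subsection{Snapshots and frustration}

A \emph{snapshot} is a smooth map $u$ from the space $\R^N$ of random strings to a Euclidean space. We measure its dependence on the random string by
\[
\size(u)=M_u(4k).
\]

\begin{lemma}[Small snapshots are nearly polynomials]\label{lem:small}
If $u:\R^N\to\R^a$ has $\size(u)\le\sigma$, then
\[
\|u(Y)-\Pi u(Y)\|_2\le\sqrt a\,\sigma\,2^{-k-1}
\qquad\text{and}\qquad
\|\Pi u(Y)-\E u(Y)\|_{2k+2}\le\sqrt a\,\sigma .
\]
\end{lemma}
\begin{proof}
Let $w$ be a coordinate of $u$. Then $\|D^jw\|\le\sigma\,j!\,(4k)^{-j}$ for $j\ge1$, so \eqref{eq:hermite} gives
\[
\Big(\sum_{i\ge j}\|w_i\|_2^2\Big)^{1/2}\le\sigma\Big(\frac{\sqrt j}{4k}\Big)^j .
\]
Taking $j=k+1$ yields $\|w-\Pi w\|_2\le\sigma2^{-k-1}$. By hypercontractivity,
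\[
\|\Pi w-\E w\|_{2k+2}\le\sigma\sum_{j=1}^k\Big(\frac{\sqrt{(2k+1)k}}{4k}\Big)^j\le\sigma .
\]
We combine the $a$ coordinates by applying the triangle inequality, in $L^1$ and in $L^{k+1}$ respectively, to the sum of their squares.
\end{proof}

\begin{definition}[Frustration]\label{def:frust}
Let $g:\R^d\to\R^d$ be Lipschitz and let $u:\R^N\to\R^d$ be a snapshot of finite size. The \emph{frustration} of $g$ on $u$ is
\[
\frust(g,u)=\big\|\,g\big(\Pi u(\tY)\big)-\Pi(g\circ u)(\tY)\,\big\|_2 .
\]
\end{definition}

Notice that $\Pi$ is defined by the Gaussian measure, whereas the norm is taken with respect to $\tY$.

\begin{definition}[Tame map]\label{def:tame}
Let $\rho\in(0,1]$. A smooth map $g:\R^d\to\R^d$ is \emph{$\rho$-tame} if $M_g(\rho)\le1$ and, for all $k$, $N$ and $\tY$,
\[
\size(u)\le\rho\quad\Longrightarrow\quad\frust(g,u)\le\sqrt d\;2^{-k}/\rho .
\]
\end{definition}

A $\rho$-tame map is also $\rho'$-tame for every $\rho'<\rho$.

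\begin{lemma}[Averages and limits]\label{lem:closed}
An average of uniformly bounded $\rho$-tame maps is $\rho$-tame. So is a uniform limit of $\rho$-tame maps.
\end{lemma}
\begin{proof}
Both $M_g(\rho)$ and $\frust(g,u)$ are convex in $g$, which proves the first claim.

Now let $g_i\to g$ uniformly. The derivatives of each positive order are uniformly bounded. By the Arzel\`a--Ascoli theorem, $g$ is smooth and the derivatives converge pointwise. Fatou's lemma gives $M_g(\rho)\le1$. Since $2k\le K$, we have $\|\Pi f(\tY)\|_2=\|\Pi f(Y)\|_2\le\sup|f|$ for every bounded $f$. Hence the frustrations converge as well.
\end{proof}

The next lemma is the only place where we use the product structure of $\Phi$.

\begin{lemma}[Local gates are tame]\label{lem:base}
The map $m_0=\nabla\Phi$ is $\rho_0$-tame for $\rho_0=1/(2Rq)$.
\end{lemma}
\begin{proof}
The map $D^im_0$ restricts a tensor to its $n$ diagonal blocks, which are mutually orthogonal, and applies $D^i\nabla\varphi_j$ to the $j$-th one. Thus $\|D^im_0\|\le i!R^i$, and $M_{m_0}(\rho_0)\le\sum_{i\ge1}2^{-i}=1$.

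Let $\size(u)\le\rho_0$. Fix a block $j$. Let $w$ be the $j$-th block of $u$, and put $\psi=\nabla\varphi_j$, $P=\Pi w$ and $c=\E w(Y)$. Let $T$ be the Taylor polynomial of $\psi$ at $c$ of degree $k$. For every $x\in\R^q$,
\[
|\psi(x)-T(x)|\le(R\,|x-c|)^{k+1}.
\]
The function $|P-c|^{2k+2}$ is a polynomial of degree at most $K$. Therefore Lemma~\ref{lem:small} shows that, \emph{both at $Y$ and at $\tY$},
\begin{equation}\label{eq:taylor}
\|\psi(P)-T(P)\|_2\le(R\sqrt q\,\rho_0)^{k+1}\le2^{-k-1}.
\end{equation}
Next, $|T(P)-\Pi(\psi\circ w)|^2$ is a polynomial of degree at most $2k^2\le K$. So $T(P)-\Pi(\psi\circ w)$ has the same $2$-norm at $\tY$ as at $Y$. At $Y$, this norm is at most
\[
\|T(P)-\psi(P)\|_2+\|\psi(P)-\psi(w)\|_2+\|\psi(w)-\Pi(\psi\circ w)\|_2
\le\big(1+R\sqrt q\,\rho_0+\sqrt q\big)2^{-k-1}.
\]
Here the first term is bounded by \eqref{eq:taylor}. For the second we use that $\psi$ is $R$-Lipschitz, together with Lemma~\ref{lem:small}. For the third we apply Lemma~\ref{lem:small} to $\psi\circ w$, whose size is at most $1$ by \eqref{eq:majorant}.

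Adding \eqref{eq:taylor} at $\tY$, we get $\|\psi(P(\tY))-\Pi(\psi\circ w)(\tY)\|_2\le2\sqrt q\,2^{-k}$. Summing the squares over the $n$ blocks gives $\frust(m_0,u)\le2\sqrt d\,2^{-k}\le\sqrt d\,2^{-k}/\rho_0$.
\end{proof}

\subsection{Testing the history of a walk}\label{sec:walk}

In this subsection $g:\R^d\to\R^d$ is $C$-Lipschitz, $Q$ is a matrix with $\|Q\|\le1/(4C)$, and $h\in(0,1]$.

\begin{definition}[Walk]\label{def:walk}
On inputs $a=(a_0,\dots,a_S)$ in $\R^d$, the walk computes
\[
v_0=0,\qquad g_s=g(a_s+v_s),\qquad v_{s+1}=(1-h)v_s+hQg_s,
\]
and outputs $W(a)=g_S$.
\end{definition}

We start with soundness. Observe that the bound does not depend on the number of steps.

\begin{lemma}[Nearly valid histories give the right output]\label{lem:sound}
Let $a_s,\tilde v_s,\tilde g_s$ be random vectors such that
\[
\tilde v_0=0,\qquad\tilde v_{s+1}=(1-h)\tilde v_s+hQ\tilde g_s,\qquad
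\|\tilde g_s-g(a_s+\tilde v_s)\|_2\le\eta
\]
for all $s$. Then $\|\tilde g_S-W(a)\|_2\le2\eta$.
\end{lemma}
\begin{proof}
Let $v_s,g_s$ be the true history on the inputs $a$, and let $e_s=\|\tilde v_s-v_s\|_2$. Then $\|\tilde g_s-g_s\|_2\le\eta+Ce_s$, and so
\[
e_{s+1}\le(1-h)e_s+\frac h{4C}(\eta+Ce_s).
\]
By induction $e_s\le\eta/(3C)$. Hence $\|\tilde g_S-g_S\|_2\le4\eta/3$.
\end{proof}

If we take for $\tilde v,\tilde g$ the true history on other inputs $a'$, we obtain
\begin{equation}\label{eq:lipschitz}
|W(a)-W(a')|\le2C\max_s|a_s-a'_s| .
\end{equation}

We turn to completeness: the truncation of the true history passes the test.

\begin{lemma}[Truncated histories are nearly valid]\label{lem:complete}
Suppose that $g$ is also $\rho$-tame, and let $r=\rho^2/(4C)$. Let $u=(u_0,\dots,u_S)$ be snapshots with $M_{u_s}(z)\le r$ for all $s$. Then $M_{W\circ u}(z)\le1$. If $z=4k$, then moreover
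\[
\big\|W\big(\Pi u(\tY)\big)-\Pi(W\circ u)(\tY)\big\|_2\le\sqrt d\;2^{-k}/r .
\]
\end{lemma}
\begin{proof}
For $0\le x\le\rho^2$, separating the linear term of the majorant gives
\[
M_g(x)\le Cx+(x/\rho)^2M_g(\rho)\le2Cx .
\]
Run the walk on the inputs $u_s(Y)$, and regard $v_s$ and $g_s$ as snapshots. We claim that $M_{v_s}(z)\le r$. This is clear for $s=0$. If it holds for $s$, then $M_{u_s+v_s}(z)\le2r\le\rho^2$, so $M_{g_s}(z)\le4Cr$ by \eqref{eq:majorant}. It follows that
\[
M_{v_{s+1}}(z)\le(1-h)r+\frac h{4C}\cdot4Cr=r .
\]
In particular, $M_{W\circ u}(z)=M_{g_S}(z)\le4Cr\le1$.

Now let $z=4k$, and put
\[
a_s=\Pi u_s(\tY),\qquad\tilde v_s=\Pi v_s(\tY),\qquad\tilde g_s=\Pi g_s(\tY).
\]
Since $\Pi$ is linear, these vectors satisfy the two equalities in Lemma~\ref{lem:sound}. Since $\size(u_s+v_s)\le\rho$, tameness gives
\[
\|\tilde g_s-g(a_s+\tilde v_s)\|_2=\frust(g,u_s+v_s)\le\sqrt d\,2^{-k}/\rho .
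\]
We conclude by Lemma~\ref{lem:sound}, using $2/\rho\le1/r$.
\end{proof}

\section{The algorithm}\label{sec:algorithm}

Fix an admissible instance. We first express $m_{t+\tau}$ through a walk that uses $m_t$. We then show that tameness passes from $m_t$ to $m_{t+\tau}$, and that the walk can be derandomized.

\subsection{Lowering the temperature by one step}

Let $0\le\tau\le1/(4C^2)$ and $0\le t\le1-\tau$. Put $Q=\tau J$ and $B=\sqrt Q$, so that $\|Q\|\le1/(4C)$ and $\|B\|\le\frac12$. Since independent Gaussians add, $e^{F_{t+\tau}(y)}=\E\,e^{F_t(y+BG)}$. Differentiating in $y$ gives
\begin{equation}\label{eq:posterior}
m_{t+\tau}(y)=\int m_t(y+Bx)\,\nu_y(dx),\qquad
\nu_y(dx)\propto e^{-|x|^2/2+F_t(y+Bx)}\,dx .
\end{equation}
The discretized Langevin walk for $\nu_y$, with noise $\xi=(\xi_0,\dots,\xi_{S-1})\in\R^{dS}$, is
\begin{equation}\label{eq:langevin}
x_0=0,\qquad x_{s+1}=(1-h)x_s+hB\,m_t(y+Bx_s)+\sqrt{2h}\,\xi_s .
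\end{equation}
Define $W_y(\xi)=m_t(y+Bx_S)$, and the linear maps
\[
O_s\xi=\sqrt{2h}\,B\sum_{i<s}(1-h)^{s-1-i}\xi_i .
\]
They satisfy $\|O_s\|^2\le\|B\|^2\cdot2/(2-h)\le1$. The vectors $v_s=Bx_s-O_s\xi$ obey the recursion of Definition~\ref{def:walk} with $g=m_t$ and inputs $a_s=y+O_s\xi$. Thus $W_y(\xi)$ is the output of that walk, and the results of Section~\ref{sec:walk} apply to it.

The following standard estimate is proved in Appendix~\ref{ap:euler}.

\begin{lemma}[The walk converges]\label{lem:euler}
If $\xi$ is a standard Gaussian vector, then for every $y$,
\[
|\E W_y(\xi)-m_{t+\tau}(y)|\le C\sqrt d\,\big(2e^{-3Sh/4}+7\sqrt h\big).
\]
\end{lemma}

\begin{lemma}[Tameness at all temperatures]\label{lem:tame}
There is a constant $\rho=\rho(q,R,C)>0$ such that $m_t$ is $\rho$-tame for every $t\in[0,1]$.
\end{lemma}
\begin{proof}
Suppose that $m_t$ is $\rho'$-tame, and let $r=\rho'^2/(4C)$. We claim that $y\mapsto W_y(\xi)$ is $r$-tame for each fixed $\xi$.

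For the bound on the majorant, apply Lemma~\ref{lem:complete} with $z=r$ and $u_s(y)=y+O_s\xi$. For the bound on the frustration, let $u$ be a snapshot of size at most $r$, and apply the lemma with $z=4k$ and $u_s=u+O_s\xi$. These snapshots have the same size as $u$, and $\Pi u_s=\Pi u+O_s\xi$. This proves the claim.

By Lemma~\ref{lem:euler}, the averages $\E W_y(\xi)$ converge to $m_{t+\tau}(y)$ uniformly in $y$ as $h\to0$ and $Sh\to\infty$. So $m_{t+\tau}$ is $r$-tame, by Lemma~\ref{lem:closed}.

Any $t\in[0,1]$ is reached from $0$ in $\ell=4C^2$ steps of length $t/\ell$. Starting from Lemma~\ref{lem:base}, we may take $\rho=\rho_\ell$, where $\rho_{i+1}=\rho_i^2/(4C)$.
\end{proof}

This is where spectral independence matters. The tameness parameter deteriorates at every step, but the Lipschitz constant is reset to $C$ by assumption. The permitted step length depends only on the Lipschitz constant, so a constant number of steps is enough.

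\subsection{Derandomizing one walk}

Let $\rho$ be as in Lemma~\ref{lem:tame}, and put $r=\rho^2/(4C)$, $N=dS$ and $L=\lceil(4k/r)^2\rceil$. Take independent copies $\tY_1,\dots,\tY_L$ of $\tY$, and let
\[
\tilde\xi=\frac{\tY_1+\dots+\tY_L}{\sqrt L}.
\]

\begin{lemma}[Limited independence fools the walk]\label{lem:fool}
If $\xi$ is a standard Gaussian vector, then for every $y$,
\[
|\E W_y(\tilde\xi)-\E W_y(\xi)|\le L\sqrt d\;2^{-k}/r .
\]
\end{lemma}
\begin{proof}
Write $\xi=(Y_1+\dots+Y_L)/\sqrt L$ with independent standard Gaussian vectors $Y_i$, and replace $Y_i$ by $\tY_i$ one at a time. Condition on all the summands except the one being replaced. As functions of that summand, the inputs of the walk are
\[
u_s(Y)=c_s+O_sY/\sqrt L
\]
for constant vectors $c_s$. These snapshots are affine, so $\Pi u_s=u_s$, and their size is at most $4k/\sqrt L\le r$. By Lemma~\ref{lem:complete},
\[
\|(W\circ u)(\tY)-\Pi(W\circ u)(\tY)\|_2\le\sqrt d\,2^{-k}/r .
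\]
On the other hand, $\E\,\Pi(W\circ u)(\tY)=\E\,\Pi(W\circ u)(Y)=\E(W\circ u)(Y)$. So each of the $L$ replacements changes the expectation by at most $\sqrt d\,2^{-k}/r$.
\end{proof}

To enumerate the noise we need a finite sample space. Appendix~\ref{ap:seeds} shows that for every prime $p\ge N$ there is a choice of $\tY$, coupled with a vector $\widehat Y$, such that
\begin{equation}\label{eq:seeds}
\E|\tY-\widehat Y|=O(N/\sqrt p)
\end{equation}
and $\widehat Y$ is uniform on an explicit list of $p^K$ points. Let $\hat\xi$ be obtained from $\tilde\xi$ by replacing each $\tY_i$ with $\widehat Y_i$. It is uniform on a list of $p^{KL}$ points. By \eqref{eq:lipschitz} and $\|O_s\|\le1$,
\begin{equation}\label{eq:finite}
|\E W_y(\hat\xi)-\E W_y(\tilde\xi)|=O\big(N\sqrt{L/p}\big).
\end{equation}

\subsection{Computing the integral}

\begin{lemma}[Computing the gradient]\label{lem:gradient}
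Given $t\in[0,1]$, $y$ and $\delta\in(0,\frac12)$, we can compute $m_t(y)$ up to Euclidean error $O(\delta)$ in deterministic time $\exp(O(\log^5(d/\delta)))$.
\end{lemma}
\begin{proof}
We choose the parameters in the following order.
\begin{enumerate}
\item Take $1/h$ and $S$ of order $\poly(d/\delta)$, so that the error in Lemma~\ref{lem:euler} is at most $\delta$.
\item Take $k=O(\log(d/\delta))$, so that the error in Lemma~\ref{lem:fool} is at most $\delta$. Then $K$ and $L$ are $O(k^2)$.
\item Take a prime $p=\poly(d/\delta)$ with $p\ge N$, so that the error in \eqref{eq:finite} is at most $\delta$.
\end{enumerate}
Let $\ell=4C^2$ and $\tau=t/\ell$. We define procedures $A_0,\dots,A_\ell$, where $A_i$ approximates $m_{i\tau}$. The procedure $A_0$ evaluates $\nabla\Phi$ up to error $\delta$. On input $y$, the procedure $A_{i+1}$ runs the walk once for every point in the list of $\hat\xi$, calling $A_i$ in place of $m_{i\tau}$, and returns the average output.

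The matrix $B$, the noise and all intermediate vectors are rounded to a small inverse polynomial absolute precision. The recursion for $v_s$ is a contraction and has polynomially many steps, so we can keep the total effect of rounding below $\delta$.

Suppose that $A_i$ has error at most $\delta_i$ on every input. By Lemma~\ref{lem:sound}, calling it changes the output of each walk by at most $2\delta_i$. Hence we may take $\delta_{i+1}=2\delta_i+4\delta$, which gives $\delta_\ell\le5\cdot2^\ell\delta=O(\delta)$.

Each procedure makes $(S+1)p^{KL}=\exp(O(\log^5(d/\delta)))$ calls to the previous one, and the depth $\ell$ of the recursion is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The function $e^{F_t}$ solves the heat equation with diffusion matrix $J$. Therefore $\partial_tF_t=H_t$, where
\[
H_t=\tfrac12\Tr(J\,Dm_t)+\tfrac12\langle m_t,Jm_t\rangle ,
\qquad\text{and so}\qquad
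F_1(y)=\Phi(y)+\int_0^1H_t(y)\,dt .
\]
We have $|m_t|\le\sqrt d$, and Lemma~\ref{lem:tame} gives $\|D^jm_t\|\le j!\rho^{-j}$ for $j\ge1$. The derivative
\[
\partial_tH_t=\tfrac12\Tr(J\,\nabla^2H_t)+\langle\nabla H_t,Jm_t\rangle
\]
involves only $J$ and the derivatives of $m_t$ of order at most $3$, so it is bounded by $\poly(d)$. Thus a Riemann sum with $\poly(d)/\eps$ terms approximates the integral within $\eps/2$.

Since $D^2m_t$ is bounded, difference quotients with step $\eps/\poly(d)$ approximate the entries of $Dm_t(y)$ within $\eps/\poly(d)$. We can therefore compute $\Phi(y)$ and the Riemann sum within $\eps/2$ by polynomially many applications of Lemma~\ref{lem:gradient}, with $1/\delta=\poly(d/\eps)$.
\end{proof}

\section{From Gaussian integrals to spin systems}\label{sec:applications}

It remains to check admissibility in each case.

\begin{repeatmain}
Fix $q$ and $C$. There is a deterministic algorithm that, given a $C$-spectrally independent $J$ with $\|J\|\le C$, a field $y$ and $\eps\in(0,\frac12)$, computes $\log Z(J,y)$ up to additive error $\eps$ in time $\exp(O(\log^5(n/\eps)))$.
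\end{repeatmain}
\begin{proof}
We may assume that $C$ is an integer. The matrix $J'=J+CI$ is positive semidefinite and has norm at most $2C$. Every configuration has $|x|^2=n$, so $Z(tJ',y)=e^{tCn/2}Z(tJ,y)$.

Take $\varphi_j(z)=\log\sum_{a=1}^qe^{z_a}$. Since $\E\,e^{\langle\sqrt{tJ'}G,x\rangle}=e^{t\langle x,J'x\rangle/2}$, the instance with matrix $J'$ has
\[
F_t(y)=\log Z(tJ',y),\qquad\nabla^2F_t(y)=\Cov(\mu_{tJ,y}).
\]
This proves the second condition of Definition~\ref{def:instance}, with constant $2C$.

For the first condition, $\nabla\varphi_j$ is a probability vector at real points, so $|\nabla\varphi_j|\le1$. Where all $|\mathrm{Im}\,z_b|\le\pi/4$, we have $|\sum_be^{z_b}|\ge\sum_b|e^{z_b}|/\sqrt2$. So in this region each entry of $\nabla\varphi_j$ is holomorphic and bounded by $\sqrt2$. By Cauchy's estimates, at real points each of the $q^{i+1}$ entries of $D^i\nabla\varphi_j$ is at most $\sqrt2\,i!\,(4/\pi)^i$. Hence $\|D^i\nabla\varphi_j\|\le i!\,(2q)^i$, and Theorem~\ref{thm:general} applies.
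\end{proof}

For the corollaries we use a formula obtained by differentiating $F_t$ twice. Let $B=\sqrt{tJ}$, and let $X$ have density proportional to $e^{-|x|^2/2+\Phi(y+Bx)}$. Then
\begin{equation}\label{eq:hessian}
\nabla^2F_t(y)=\E\,\nabla^2\Phi(y+BX)+\Cov\big(\nabla\Phi(y+BX)\big).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:ising}]
Adding a rational multiple of the identity to $J$ multiplies the sum by a known factor. So we may assume that $0\preceq J\preceq(1-\gamma/2)I$. Take $q=1$ and $\varphi_j(z)=\log(2\cosh z)$. As above, $e^{F_1(y)}$ is the required sum. Since $|\tanh z|\le1$ for $|\mathrm{Im}\,z|\le\pi/4$, the first condition holds with $R=2$.

We have $0\preceq\nabla^2\Phi\preceq I$, so the potential of $X$ has Hessian at least $(\gamma/2)I$. For such a density, the Brascamp--Lieb inequality~\cite{BL76} states that $\mathrm{Var}\,f(X)\le(2/\gamma)\,\E|\nabla f(X)|^2$. The map $x\mapsto\nabla\Phi(y+Bx)$ is $1$-Lipschitz. Thus \eqref{eq:hessian} gives $0\preceq\nabla^2F_t\preceq(1+2/\gamma)I$, and the instance is admissible.
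\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:concave}]
Take $q=1$, $J=AA^T$ and $\varphi_j(z)=-\log(1+e^{-z})$. Then $\|J\|\le C^2$, and $e^{F_1(y)}$ is the required expectation. The derivative $\varphi_j'(z)=(1-\tanh(z/2))/2$ is bounded by $1$ for $|\mathrm{Im}\,z|\le\pi/2$, so the first condition holds with $R=1$.

Equation \eqref{eq:hessian} gives $\nabla^2F_t\succeq-RI$. Since $\Phi$ is concave, and marginals of log-concave functions are log-concave (Pr\'ekopa's theorem; see~\cite{BL76}), we also have $\nabla^2F_t\preceq0$. The instance is therefore admissible.
\end{proof}

\appendix

\section{Convergence of the Langevin walk}\label{ap:euler}

\begin{repeateuler}
If $\xi$ is a standard Gaussian vector, then for every $y$,
\[
|\E W_y(\xi)-m_{t+\tau}(y)|\le C\sqrt d\,\big(2e^{-3Sh/4}+7\sqrt h\big).
\]
\end{repeateuler}
\begin{proof}
Let $b(x)=B\,m_t(y+Bx)$. This map is $\frac14$-Lipschitz and satisfies $|b|\le\sqrt d/2$. The diffusion
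\[
dX_\theta=(-X_\theta+b(X_\theta))\,d\theta+\sqrt2\,d\beta_\theta,
\]
where $\beta$ is a Brownian motion, has stationary law $\nu_y$. Start it from this law.

Integration by parts gives $\E|X_0|^2=d+\E\langle X_0,b(X_0)\rangle$, whence $\|X_0\|_2\le2\sqrt d$. By stationarity, for $0\le\theta\le h$,
\[
\|X_\theta-X_0\|_2\le\tfrac52\theta\sqrt d+\sqrt{2\theta d}\le4\sqrt{hd}.
\]
Couple the diffusion with \eqref{eq:langevin} by setting $\sqrt h\,\xi_s=\beta_{(s+1)h}-\beta_{sh}$, and let $e_s=\|x_s-X_{sh}\|_2$. The map $x\mapsto(1-h)x+hb(x)$ is $(1-3h/4)$-Lipschitz, and the drift of the diffusion is $\frac54$-Lipschitz. Therefore
\[
e_{s+1}\le(1-3h/4)\,e_s+5h\sqrt{hd},
\]
and so $e_S\le2\sqrt d\,e^{-3Sh/4}+7\sqrt{hd}$. The map $x\mapsto m_t(y+Bx)$ is $C$-Lipschitz, and the lemma follows from \eqref{eq:posterior}.
\end{proof}

\section{A finite sample space}\label{ap:seeds}

We prove \eqref{eq:seeds}. Let $U_1,\dots,U_N\in\{0,\dots,p-1\}$ be the values, at $N$ distinct points, of a uniformly random polynomial of degree less than $K$ over $\mathbb F_p$. These values are uniform and $K$-wise independent. Let $\zeta_1,\dots,\zeta_N$ be independent and uniform on $(0,1)$, and let $\Psi$ be the quantile function of the standard Gaussian. Define the $i$-th coordinates of $\tY$ and $\widehat Y$ to be
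\[
\Psi\Big(\frac{U_i+\zeta_i}p\Big)\qquad\text{and}\qquad\Psi\Big(\frac{U_i+1/2}p\Big),
\]
respectively. The coordinates of $\tY$ are $K$-wise independent standard Gaussians. The vector $\widehat Y$ is determined by the $p^K$ choices of the polynomial.

Consider the expected absolute difference in one coordinate. Since $\Psi$ is increasing, the values $1\le U_i\le p-2$ contribute at most the telescoping sum
\[
\frac{\Psi(1-1/p)-\Psi(1/p)}p=O\Big(\frac{\sqrt{\log p}}p\Big).
\]
The two extreme values of $U_i$ have total probability $2/p$. By the Cauchy--Schwarz inequality and the bound $|\Psi(1/(2p))|=O(\sqrt{\log p})$, they contribute $O(1/\sqrt p)$. Summing over the $N$ coordinates gives \eqref{eq:seeds}.

\end{document}
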